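\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\W}{{\mathbf W}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\sM}{{\mathsf M}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Balanced quartic energy estimates and long lifespans for rough two dimensional gravity waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two dimensional gravity waves on deep water, on the line and on the circle, in the holomorphic coordinates of Hunter, Ifrim and Tataru. We prove scale invariant quartic energy estimates, for data of any size and in every Sobolev space above scaling. The growth rate is the cube of a pointwise norm which is only $1/6$ of a derivative above scaling. There are two applications. (i) A solution continues as long as a scale invariant control norm stays bounded and the slope and velocity lie in $L^3_t(\dot C^{1/6}\times \dot C^{2/3})$. (ii) The cubic lifespan $\epsilon^{-2}$ improves to $\epsilon^{-3}$, while the norm in which the slope has to be small drops from $H^1$ to $H^{2/3}$. On the line we reach $\epsilon^{-6}$ for data of small energy with slope small in $H^s$, $s>19/24$.
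\end{abstract}

\maketitle

\section{Introduction}

We consider irrotational gravity waves, decaying or periodic, on a two dimensional ideal fluid of infinite depth. Hunter, Ifrim and Tataru \cite{HIT} proved cubic energy estimates for this problem. From these they obtained local well-posedness half a derivative above scaling, a continuation criterion, and a lifespan $\epsilon^{-2}$ for data of size $\epsilon$.

Later work has followed two separate routes. Ai, Ifrim and Tataru \cite{AIT} lowered the regularity to a quarter of a derivative above scaling, with the same lifespan. On the other hand, the cancellation of four wave interactions found by Dyachenko and Zakharov \cite{DZ}, see also \cite{CWo}, led to longer lifespans for more regular data, in the work of Berti, Feola and Pusateri \cite{BFP}, Wu \cite{Wu20}, and Deng, Ionescu and Pusateri \cite{DIP}. Here we use this cancellation at a regularity below that of \cite{AIT}. We obtain:

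(i) balanced quartic energy estimates, with no smallness assumption;

(ii) a scale invariant continuation criterion at the level of a $C^{7/6}$ surface;

(iii) the lifespans of \cite{BFP,DIP} for rough data.

We count degrees as in \cite{HIT}. Thus a quartic estimate is one in which the energy increment is of degree five; it is called quintic in \cite{Wu20,DIP}.

Let $Z=\alpha+W$ be the conformal parametrization of the surface, with $\alpha\in\mathbb R$ or $\mathbb S^1$, and let $Q$ be the holomorphic velocity potential. Holomorphic always refers to the lower half-plane, in whose closure $Z_\alpha$ has no zeros. We denote by $P$ the projection onto holomorphic functions, and $\bar P=I-P$. The unknowns are
\[
\W=W_\alpha,\qquad R=\frac{Q_\alpha}{1+\W},\qquad V=\frac1{1+\W}=1-Y .
\]
The differentiated water wave system of \cite{HIT} reads
\begin{equation}\label{ww}
\left\{
\begin{aligned}
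&D_tV=V(b_\alpha-V\bar R_\alpha),\\
&D_tR=i-i\fa V,
\end{aligned}\right.
\qquad D_t=\partial_t+b\partial_\alpha ,
\end{equation}
where
\[
b=\Theta+\bar\Theta,\qquad \Theta=P[\bar VR],\qquad
\fa=1+a,\qquad a=i\big(\bar P[\bar RR_\alpha]-P[R\bar R_\alpha]\big).
\]
On the circle $\W$ and $R$ have mean zero, and the mean of $b$ plays no role.

We measure solutions by $N_s=\|(\W,R)\|_{\dot H^s\times\dot H^{s+1/2}}$, which is scale invariant for $s=\frac12$. Our control norms are
\[
A=\|\W\|_{L^\infty}+\|Y\|_{L^\infty}+\|R\|_{\dot B^{1/2}_{\infty,2}},\qquad
A_{\frac16}=\|\W\|_{\dot B^{1/6}_{\infty,3}}+\|R\|_{\dot B^{2/3}_{\infty,3}} .
\]
We also set $w=\log V$ and $u=(w,|D|^{1/2}R)$, and write $u_\lambda=P_\lambda u$ for the dyadic pieces.

We take the local theory from \cite[Theorem 1 and Section 4]{HIT}. Data in $\cH_1=H^1\times H^{3/2}$ generate a solution in $C_t\cH_1$, for a time which depends only on $N_0+N_1$ and $\|Y\|_{L^\infty}$. The solution depends continuously on the data, and higher regularity persists. In particular, on compact time intervals it is the limit in $C_t\cH_1$ of the smooth (that is, $H^\infty$) solutions with frequency truncated data. Below, membership in $\cH_1$ serves only to define the flow.

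The energy estimates are as follows.

\begin{theorem}\label{t:ee}
For each $s>\frac12$ there is a functional $E_s$, on $\mathbb R$ and on $\mathbb S^1$, with the following properties.

(i) Every smooth solution of \eqref{ww} satisfies
\begin{equation}\label{ee}
\Big|\frac{d}{dt}E_s\Big|\lesssim_A A_{\frac16}^3\,N_s^2 .
\end{equation}

(ii) There are $c,C>0$, depending on $s$ and on a bound for $A$, such that if $\lambda_0\ge0$ and $\|u_\lambda\|_{L^\infty}\le c$ for all $\lambda\ge\lambda_0$, then
\[
E_s+C\lambda_0^{2s}N_0^2\approx_A N_s^2+\lambda_0^{2s}N_0^2 .
\]
In particular $E_s\approx N_s^2$ if $A\ll1$.
\end{theorem}

The growth rate in \cite{HIT} is $AB$, with $B=\||D|^{1/2}\W\|_{BMO}+\|R_\alpha\|_{BMO}$. In \cite{AIT} it is $A_{1/4}^2$, where $A_{1/4}$ is the $\dot B^{1/4}_{\infty,2}\times\dot B^{3/4}_{\infty,2}$ norm; note that $A_{1/6}^3\lesssim AA_{1/4}^2$. The quartic estimate of \cite{DIP} is for small solutions, and its rate is the cube of a norm with four derivatives of the surface in $L^\infty$.

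Our first application concerns large data.

\begin{theorem}\label{t:cont}
Let $(\W,R)\in C([0,T);\cH_1)$ solve \eqref{ww} on $\mathbb R$ or $\mathbb S^1$, with $T<\infty$. If
\[
\sup_{t<T}A(t)<\infty,\qquad \int_0^T\big(\|\W\|_{\dot C^{1/6}}+\|R\|_{\dot C^{2/3}}\big)^3dt<\infty ,
\]
then the solution extends past $T$.
\end{theorem}

Theorem 1 of \cite{HIT} asks that $A$ and $B$ be bounded, and \cite{AIT} asks that $A$ be small and $A_{1/4}\in L^2_t$. Both conditions imply ours. Craig and Wayne \cite{CW} asked which H\"older bounds prevent breakdown. The criteria of \cite{WZ,dP,IPTT}, valid in all dimensions, are at the level of a Lipschitz velocity. In our setting a $C^{2/3}$ velocity and a $C^{7/6}$ surface suffice.

Next we turn to small data.

\begin{theorem}\label{t:life}
Suppose that $\cH_1$ data on $\mathbb R$ or $\mathbb S^1$ satisfy $N_0+N_{2/3}\le\epsilon\ll1$. Then the solution exists for $0\le t\le c\epsilon^{-3}$, with $c$ universal, and $N_0+N_{2/3}\lesssim\epsilon$ there. For each $\sigma>\frac12$, if $\epsilon$ is small depending on $\sigma$, then also $N_\sigma(t)\lesssim_\sigma N_\sigma(0)$ on this interval.
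\end{theorem}

Theorem 2 of \cite{HIT} gives $\epsilon^{-2}$ when $N_0+N_1\le\epsilon$, and \cite{AIT} replaces $N_1$ by $N_{3/4}$. The lifespan $\epsilon^{-3}$ was obtained in \cite{BFP} for very regular periodic data, and in \cite{Wu20} with smallness at the level of $N_{1/2}+N_{3/2}$. Wu's theorem also allows steep waves, which ours does not. The index $\frac23$ is the only one for which a lifespan $N_s^{-3}$ is scale invariant.

On the line, dispersion gives more.

\begin{theorem}\label{t:line}
Let $\frac{19}{24}<s\le1$. Suppose that $\cH_1$ data on $\mathbb R$ satisfy
\[
\|(W,Q)\|_{L^2\times\dot H^{1/2}}+N_s\le\epsilon\ll_s1 .
\]
Then the solution exists for $0\le t\le c_s\epsilon^{-6}$, and these norms remain $O(\epsilon)$.
\end{theorem}

This lifespan is due to \cite{DIP}, for $s\ge\frac{13}2$, and follows Zheng's bound $\epsilon^{-4}$ in \cite{Zh}.

We do not prove that these results are optimal. The power three in \eqref{ee}, and in Theorem~\ref{t:life} on the circle, is expected to be sharp because of five wave resonances; see \cite{CWo,DIP}, and \cite{QF} for longer times once some data are excluded. We do not expect $\frac{19}{24}$ to be sharp, and we do not reach the time $\epsilon^{-8}$ conjectured for the line, see \cite{IPT}.

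The proof of Theorem~\ref{t:ee} follows the modified energy method of \cite{HITW,HIT}, and the aim of balancing the derivatives comes from \cite{AIT}. The new point is that the error terms need not be computed. Low frequencies act on high frequencies by rotating and dilating the surface and by changing the gravity. We build an energy which is exactly covariant under these changes. Its time derivative then vanishes to fifth order at every constant state, and we show that this alone forces a balanced bound.

Section~\ref{s:nf} contains the algebra at the rest state. Section~\ref{s:bal} proves the general balanced bound, and Section~\ref{s:ee} applies it to prove Theorem~\ref{t:ee}. Theorem~\ref{t:cont} is proved in Section~\ref{s:cont}, and Theorems~\ref{t:life} and \ref{t:line} in Section~\ref{s:life}. Appendix~\ref{s:app} has two lemmas on piecewise polynomial symbols.

\section{The normal form energy}\label{s:nf}

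We put $D=i\partial_\alpha$ and say that $e^{-i\xi\alpha}$ has frequency $\xi$, so that holomorphic functions have frequencies $\xi\ge0$. With $\delta f=f(\alpha)-f(\beta)$, let
\[
\Gamma(f,g)=\frac1{2\pi}\int_{\mathbb R}\frac{\delta f\,\delta g}{(\alpha-\beta)^2}\,d\beta .
\]
Its symbol is $\gamma(\xi,\eta)=\min(|\xi|,|\eta|)$ if $\xi\eta<0$, and zero otherwise. Comparing symbols gives $a=\Gamma(R,\bar R)$, hence $0\le a\lesssim A^2$. For holomorphic $F,G$ it also gives
\begin{equation}\label{gam}
\partial_\alpha P[\bar GF]=\bar GF_\alpha+i\Gamma(\bar G,F),\qquad
\partial_\alpha \bar P[\bar GF]=\bar G_\alpha F-i\Gamma(\bar G,F).
\end{equation}
We write $n=|V|^2$ and $U=iY$. Since $w=P\log n$, the Moser estimates show that the $\dot H^s$ and $\dot B^{1/6}_{\infty,q}$ norms of $w$ and $U$ are bounded by those of $\W$, with constants depending on $A$. They also give $\|U\|_{\dot H^s}\approx_A\|\W\|_{\dot H^s}$.

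The notation $O(k)$ stands for an expression whose Taylor series in $(U,R)$, or equivalently in $(w,R)$, starts in degree at least $k$. In this section we work on the line. The conclusions are identities between continuous symbols, so they hold on the circle too.

\subsection{An exact identity}
For holomorphic $F$ define
\[
\cD F=D_tF+iV\Gamma(\bar R,F),\qquad KF=VDP[\bar VF].
\]
By \eqref{gam}, $\cD F=F_t+(b-\bar RV)F_\alpha+V\partial_\alpha P[\bar RF]$. This is holomorphic, because $b-\bar RV=P[R\bar V-\bar RV]$. The operator $K$ is symmetric for $(F,G)=\int F\bar G\,d\alpha$, and $K1=0$.

Let $\sM(F_1,F_2,F_3,F_4)$ be the form in $F_1,\bar F_2,F_3,\bar F_4$ with symbol $\min_j\xi_j$, where $\xi_j\ge0$ is the frequency of $F_j$ and $\xi_1+\xi_3=\xi_2+\xi_4$. Set
\[
\sB(F,G)=\sM(R,U,F,G)+\sM(U,R,F,G).
\]
The next lemma is a reformulation of identities of Wu \cite[Section 2]{Wu20}.

\begin{lemma}\label{l:exact}
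For a smooth solution and holomorphic $F,G$ we have
\begin{gather}
\cD R=U,\qquad \cD U=-KR,\label{ex1}\\
\tfrac{d}{dt}(F,G)=(\cD F,G)+(F,\cD G)+\sB(F,G),\label{ex2}\\
([\cD,K]F,G)=\sB(F,KG).\label{ex3}
\end{gather}
\end{lemma}

\begin{proof}
The first relation in \eqref{ex1} is immediate. By \eqref{gam}, $\bar\Theta_\alpha=\bar R_\alpha V-i\Gamma(\bar R,V)$. Hence $\cD V=V\Theta_\alpha$, which is the second.

The left side of \eqref{ex2} minus the two $\cD$ terms equals
\[
\int\Theta_\alpha F\bar G+i\bar VF\,\Gamma(R,\bar G)\,d\alpha+\int\bar\Theta_\alpha F\bar G-iV\bar G\,\Gamma(\bar R,F)\,d\alpha .
\]
As a form in $R,\bar V,F,\bar G$ the first integral has symbol
\[
-i(\xi_1-\xi_2)_++i\min(\xi_1,\xi_4)=i\min_j\xi_j .
\]
Since $V=1+iU$, it equals $\sM(R,U,F,G)$. By conjugation the second is $\sM(U,R,F,G)$.

For \eqref{ex3}, let $\langle f,g\rangle=(Df,g)$, $\cT f=VDf$ and $\cT^*F=P[\bar VF]$. Then $(F,\cT f)=\langle\cT^*F,f\rangle$ and $K=\cT\cT^*$. The form $\langle\cdot,\cdot\rangle$ is invariant under reparametrization, so for holomorphic $f,g$
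\[
\tfrac d{dt}\langle f,g\rangle=\langle PD_tf,g\rangle+\langle f,PD_tg\rangle .
\]
Next, $\bar PD_tf=\bar P[\bar RVf_\alpha]$ and $V\partial_\alpha D_tf=(D_t+V\bar R_\alpha)(Vf_\alpha)$. With \eqref{gam} this gives $\cT PD_t=\cD\cT$. Differentiating $(F,\cT f)=\langle\cT^*F,f\rangle$ in time we find
\begin{equation}\label{ex4}
\langle PD_t\cT^*F,f\rangle=(\cD F,\cT f)+\sB(F,\cT f).
\end{equation}
The choice $f=\cT^*G$ yields \eqref{ex3}.
\end{proof}

\subsection{The quartic correction}
Fix an integer $l\ge0$. For $\kappa>0$ let
\[
\chi_\kappa(\xi)=\Big(\frac{\xi}{\kappa+\xi}\Big)^l,\qquad \varphi=\chi_\kappa^2,\qquad
\cE_\kappa=(\varphi(K)U,U)+(K\varphi(K)R,R).
\]
Resolvents of $K$ are only used as formal Neumann series around $K=D$.

Consider real polynomials in $(x_1,\dots,x_4,\kappa)$ divided by a power of $\prod(\kappa-x_j^2)$. Such a function can be written uniquely as
\[
p=\sum_{\iota\in\{0,1\}^4}x^\iota p_\iota(\xi),\qquad \xi_j=-x_j^2 .
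\]
Put $v_0=R$ and $v_1=U$. We denote by $[p]$ the sum over $\iota$ of the forms in $v_{\iota_1},\bar v_{\iota_2},v_{\iota_3},\bar v_{\iota_4}$ with symbols $p_\iota(\xi)\min_j\xi_j$. Thus $x_j$ acts as the time derivative of the $j$-th factor under the linear flow $R_t=U$, $U_t=-DR$. With $\Sigma_1=\sum x_j$ and $\Sigma_2=x_1^2-x_2^2+x_3^2-x_4^2$ we have
\begin{equation}\label{rules}
\tfrac d{dt}[p]=[\Sigma_1p]+O(5),\qquad [\Sigma_2p]=0 .
\end{equation}
The permutations $(13)$, $(24)$, $(12)(34)$ do not change $\Re[p]$. We call $p$ symmetric if it is invariant under them; then $[p]$ is real. A \emph{mixed pair} $\{i,j\}$ consists of an odd and an even index. There are four of them, and $\{i',j'\}$ denotes the complementary pair.

\begin{proposition}\label{p:nf}
There is a symmetric $q$, homogeneous of degree two in $(x,\sqrt\kappa)$, such that $\frac d{dt}(\cE_\kappa+[q])=O(5)$. If $x\in(i\mathbb R)^4$ and $\Sigma_2=0$, then
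\begin{equation}\label{qbd}
|q|\lesssim|x|^2\min(1,|x|^2/\kappa)^{2l}.
\end{equation}
If $x_3^2=x_4^2=-\xi<0$, then
\begin{equation}\label{ward}
4q(0,0,x_3,x_4)=-x_3x_4\big(2\varphi(\xi)+\xi\varphi'(\xi)\big)-\xi\big(3\varphi(\xi)+\xi\varphi'(\xi)\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $(\psi,F)$ be $(\varphi,U)$ or $(\xi\varphi,R)$. By \eqref{ex2}, \eqref{ex3} and the resolvent identity,
\[
\tfrac d{dt}(\psi(K)F,F)-2\Re(\psi(K)\cD F,F)
\]
equals, up to $O(5)$, the form $\sB(F,F)$ with its symbol multiplied by
\[
\psi(\xi_3)+\xi_4\frac{\psi(\xi_3)-\psi(\xi_4)}{\xi_3-\xi_4}=\frac{\xi_3\psi(\xi_3)-\xi_4\psi(\xi_4)}{\xi_3-\xi_4}.
\]
The two $\cD$ terms cancel by \eqref{ex1}. Adding the others we get
\[
\tfrac d{dt}\cE_\kappa=[(x_1+x_2)\Phi(x_3,x_4)]+O(5),\qquad
\Phi(x,x')=\frac{\mu(x)+\mu(x')}{x+x'},
\]
where $\mu(x)=-x^3\varphi(-x^2)$ is odd. The symmetrization of the symbol is
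\begin{equation}\label{psym}
p=\frac14\sum_{\rm mixed}(x_i+x_j)\Phi(x_{i'},x_{j'})
=\frac{\Sigma_1}4\sum_{\rm mixed}\Phi(x_i,x_j)-\frac12\sum_j\mu(x_j).
\end{equation}

We now divide, in the manner of \cite{IT}. Write $\mu(x)+\mu(x')=S(x+x',x^2+x'^2)$ with $S$ rational. Then
\[
\sum_j\mu(x_j)=S(x_1+x_3,x_1^2+x_3^2)-S(-x_2-x_4,x_2^2+x_4^2)=\Sigma_1q_1+\Sigma_2q_2,
\]
with $q_1,q_2$ homogeneous and in our class. By averaging we may take $q_1$ symmetric. Put $q=\frac12q_1-\frac14\sum_{\rm mixed}\Phi(x_i,x_j)$. Then $p+\Sigma_1q$ is a multiple of $\Sigma_2$, and \eqref{rules} gives the first claim.

On the imaginary axis $|\mu^{(j)}(x)|\lesssim|x|^{3-j}\min(1,|x|^2/\kappa)^{2l}$ for $j\le2$. This bounds $\Phi$. On $\Sigma_2=0$ the function $q_1$ is a difference quotient of $S$ in its first variable, and
\[
\partial_1S=\frac{x'\mu'(x)-x\mu'(x')}{x'-x}=\mu'(x)-x\,\frac{\mu'(x')-\mu'(x)}{x'-x}.
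\]
This proves \eqref{qbd}.

Finally, $q=-p/\Sigma_1$ on $\Sigma_2=0$. The first formula in \eqref{psym} gives
\[
4p(0,0,x,x)=2\mu(x),\qquad 4p(t,t,x,-x)=2t\mu'(x)+4t\mu(x)/x+O(t^2).
\]
So $4q$ equals $-\xi\varphi$ at $(0,0,x,x)$ and $-\xi(5\varphi+2\xi\varphi')$ at $(0,0,x,-x)$. This is \eqref{ward}.
\end{proof}

\section{Balanced bounds for covariant densities}\label{s:bal}

In this section and the next we fix $s>\frac12$ and an integer $l\ge s+1$.

\subsection{Symbols and densities}
Let $\xi$ range over a closed convex polyhedral cone, cut into pieces by finitely many hyperplanes through the origin, and let $|\xi|=\sum|\xi_j|$. A \emph{symbol} is a function
\[
m(\xi,z)=\frac{\cN(\xi,z)}{\prod_j(z+\ell_j(\xi))},\qquad z>0,
\]
where $\cN$ is continuous, homogeneous, and polynomial in $(\xi,z)$ on each piece, and the $\ell_j\ge0$ are continuous and linear on each piece. Symbols are locally Lipschitz. The class is stable under products, sums of equal degree, piecewise linear substitutions in $\xi$, and $z\partial_z$.

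A \emph{two scale limit} is a path $(\xi,z)=(\xi^0,z^0)+h(\xi^1,z^1)$ with $h\downarrow0$ and $(\xi^0,z^0)\ne0$. A variable is \emph{low} if it tends to zero, and \emph{high} otherwise. Along such a path a symbol is rational in $h$ for small $h$. Its order of vanishing $\ord m$ is therefore an integer or $+\infty$, and it is nonnegative if $z$ is high. Lagrange interpolation of the numerator gives
\[
|z\partial_zm(\xi,z)|\lesssim\max_{1\le j\le J}|m(\xi,jz)|
\]
for some $J$. Hence the conditions on $\ord m$ below are inherited by $z\partial_zm$.

A \emph{density} $f=f(z;V,R,\fa)$ is a finite sum of terms
\[
n^i\fa^j\,m(f_1,\dots,f_k),\qquad i,j\in\mathbb Z,\quad f_1,\dots,f_k\in\{V,\bar V,R,\bar R,\fa\},
\]
where $m(\cdots)$ is the multilinear operator with symbol $m$. Here $\fa$ is regarded as an independent argument. The inputs $R,\bar R$ are called \emph{velocities}. In a two scale limit, $r$ always denotes the number of velocities with low frequency. The density has \emph{degree} $d$ if the homogeneity of each symbol is $d$ plus half its total number of velocities. It is \emph{covariant} if, at fixed $z$, the substitution
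\begin{equation}\label{cov}
(V,R,\fa)\to\Big(cV,\ g^{1/2}\frac{c}{|c|}R,\ g\fa\Big),\qquad c\in\mathbb C\setminus\{0\},\quad g>0,
\end{equation}
multiplies it by a power of $|c|$ times a power of $g$.

\begin{definition}
A covariant density of degree $d\in\{0,\frac12\}$ is admissible if each of its symbols vanishes when at most one frequency is nonzero, and satisfies in all two scale limits:

(A1) $\ord m>r/2$ if $z$ is high and $r\ge1$;

(A2) $\ord m\ge(r-1)/2$ if $z$ is low;

(A3) $\ord m\ge r/2+2l$ if all frequencies are low.
\end{definition}

The expression $\Gamma(R,\bar R)$ fails (A1). This condition says that low frequency velocities matter, to leading order, only through $\fa$.

For an admissible $f$ and a smooth state, now with $\fa=1+\Gamma(R,\bar R)$, we set
\[
I_\kappa[f]=\int f(\kappa\fa/n;V,R,\fa)\,d\alpha,\qquad I[f]=\int_0^\infty\kappa^{2s}I_\kappa[f]\,\frac{d\kappa}\kappa .
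\]
The integrand at $\alpha$ is computed with the constant $z=\kappa\fa(\alpha)/n(\alpha)$. The $\alpha$ integral is understood on the Fourier side, where it converges because every term is at least quadratic. Put
\[
\omega(t)=t^{2l-\frac12}(1+t)^{\frac32-2l}\approx\min(t,t^{2l-\frac12}).
\]
By Lemma~\ref{l:two}, $|m|\lesssim|\xi|^{\deg m}\omega(|\xi|/z)$. Since $1<2s<2l-\frac12$, the $\kappa$ integral converges. After the change of variable $\kappa\to z$, $I[f]$ is a sum of multilinear forms with symbols of polynomial growth and weights which are powers of $n$ and $\fa$. It is thus a smooth function of $(w,R)$ in a high Sobolev space.

\begin{proposition}\label{p:bal}
Let $f$ be admissible of degree $d$, with $I_\kappa[f]=O(k)$ for every $\kappa>0$.

a) If $d=\frac12$ and $k=5$, then $|I[f]|\lesssim_AA_{\frac16}^3N_s^2$.

b) If $d=0$ and $k=3$, then $|I[f]|\lesssim_A\sum_{\nu\lesssim\lambda}(\nu/\lambda)^{1/2}\|u_\nu\|_{L^\infty}\,\lambda^{2s}\|u_\lambda\|_{L^2}^2$.
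\end{proposition}

\subsection{Proof of Proposition~\ref{p:bal}}

{\bf Step 1: Expansion in frequency.} We iterate the telescoping argument of Meyer \cite{Me}. Write $I=I[f]$ as a function of $u$. In this proof $u^\lambda$ is a smooth truncation to frequencies $\lesssim\lambda$, with $\lambda$ a continuous parameter, and $u_\lambda=\lambda\partial_\lambda u^\lambda$. Since $I^{(j)}(0)=0$ for $j<k$, applying the fundamental theorem of calculus $k$ times gives
\[
I(u)=\int_{\lambda_1>\dots>\lambda_k}I^{(k)}(u^{\lambda_k})[u_{\lambda_1},\dots,u_{\lambda_k}]\prod_j\frac{d\lambda_j}{\lambda_j}.
\]
We will show that for every $M$ the integrand is bounded by
\begin{equation}\label{goal}
C_{A,M}\,\lambda_1^{2s+d-\frac12}\lambda_k^{\frac12}\log^C\!\Big(\frac{2\lambda_3}{\lambda_k}\Big)\Big(\frac{\lambda_2}{\lambda_1}\Big)^M
\|u_{\lambda_1}\|_{L^2}\|u_{\lambda_2}\|_{L^2}\prod_{j\ge3}\|u_{\lambda_j}\|_{L^\infty}.
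\end{equation}
Part (b) follows by the Cauchy--Schwarz inequality. Part (a) follows in the same way, using Young's inequality and
\[
\lambda_5^{1/2}\log^C(2\lambda_3/\lambda_5)\lesssim(\lambda_3\lambda_4\lambda_5)^{1/6}(\lambda_5/\lambda_3)^{1/12}.
\]

{\bf Step 2: The form of $I^{(k)}$.} Let $V_0,R_0,\fa_0,n_0$ belong to the background $u^{\lambda_k}$, and let $(w_j,R_j)$ correspond to the increment $u_{\lambda_j}$. Set
\[
V=V_0e^{\sum t_jw_j},\qquad R=R_0+\sum t_jR_j,\qquad \fa=\fa_0+\Gamma(R,\bar R)-\Gamma(R_0,\bar R_0),
\]
and, with a large integer $M_0$,
\begin{equation}\label{P}
\cP(z)=(n_0\fa_0)^{M_0}\,\partial_{t_1}\cdots\partial_{t_k}\big|_{t=0}\,f\Big(z\frac{\fa n_0}{\fa_0n};V,R,\fa\Big).
\end{equation}
Substituting $z=\kappa\fa_0/n_0$ at each $\alpha$, the integrand of Step 1 becomes
\[
\int_0^\infty z^{2s}\int\psi\,\cP(z)\,d\alpha\,\frac{dz}z,\qquad \psi=(n_0/\fa_0)^{2s}(n_0\fa_0)^{-M_0}.
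\]
The factor $(n_0\fa_0)^{M_0}$ clears all negative powers. So $\int\psi\cP\,d\alpha$ is a finite sum of multilinear forms. Their inputs are one of $w_j,\bar w_j,R_j,\bar R_j$ for each $j$, together with \emph{background inputs}, namely $\psi$ and some copies of $V_0,\bar V_0,R_0,\bar R_0,\fa_0$. We treat $V_0,R_0,\fa_0,\psi$ as independent, add up the forms with the same list of inputs, and symmetrize in equal inputs.

Let $p(\Xi,z)$ be one of the resulting symbols. Here $\Xi=(\xi_1,\dots,\xi_k,\eta)$ has sum zero, and $\eta$ lists the background frequencies.

{\bf Step 3: The symbol bound.} Let $\xi_*=\min_j|\xi_j|$ and $\nu_+=\max(\xi_*,|\eta|)$. Let $\nu_-$ be the smallest among $\xi_*$ and the absolute frequencies of the inputs $R_0,\bar R_0$. We claim that
\begin{equation}\label{sb}
|p|\lesssim\cW:=|\Xi|^{d-\frac12}\Big(\frac{\nu_-\nu_+}{\xi_*}\Big)^{\frac12}\omega\Big(\frac{|\Xi|}z\Big)\prod_{\rm velocities}|\Xi_i|^{\frac12},
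\qquad |\nabla_\Xi p|\lesssim\frac{\cW}{\min(z,\nu_-)}.
\end{equation}
Apply Lemma~\ref{l:two} to the numerator of $p$, with $\cW$ times the denominator as the weight. It then suffices to check $\ord p\ge\ord\cW$ in two scale limits.

The factor $(\nu_-\nu_+/\xi_*)^{1/2}$ has order $\frac12$ in the following two cases, and order zero otherwise:

(I) all $\xi_j$ are high, and some input $R_0$ or $\bar R_0$ is low;

(II) some $\xi_j$ is low, and all background frequencies are low.

In each term of \eqref{P}, a velocity is either a velocity input of $f$ or an argument of $\Gamma$. As $\gamma(\xi,\xi')\le|\xi\xi'|^{1/2}$, the symbol $p$ inherits (A2) and (A3). These settle the limits in which $z$ is low, or all of $\Xi$ is low.

In the remaining limits every term has order at least $r/2$. By (A1), the order is larger unless all low velocities sit in factors $\Gamma$ with two low arguments. Since orders are integers, it remains to show that $\ord p>r/2$ in cases (I) and (II). In case (I) this is clear, because each $\Gamma$ has an increment as one of its arguments.

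In case (II) we freeze the coefficients. Let $H$ be the set of $j$ with $\xi_j$ high. Then $|H|<k$, and the limiting frequencies $\xi_j^0$, $j\in H$, have sum zero. With $y=h\alpha$, we evaluate $\cP$ on the following inputs:
\begin{itemize}
\item $V_0$, $\fa_0$ and $h^{1/2}R_0$ are fixed trigonometric polynomials in $y$, with arbitrary real frequencies of the appropriate signs, and with $V_0,\fa_0$ close to $1$;
\item the $j$-th increment is $e^{-i\xi_j\alpha}$, placed in the component $w_j$, $\bar w_j$, $R_j$ or $\bar R_j$ under consideration, and multiplied by $h^{-1/2}$ if it is a low velocity.
\end{itemize}
Here the derivative in \eqref{P} is extended complex linearly in the increments. The result is a function of $y$ alone. It is a polynomial in the Fourier coefficients of the background and their conjugates. Up to positive constants and phases, the coefficients of this polynomial are the values of $h^{-r/2}p$. We must show that it tends to zero with $h$.

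The terms with a low velocity outside a factor $\Gamma(\text{low},\text{low})$ tend to zero, as we saw. Those factors themselves are functions of $y$ independent of $h$. Since the symbols of $f$ are continuous, in the limit functions of $y$ pass through them as constants. Hence the limit at $y$ is $(n_0\fa_0)^{M_0}\prod_{j\notin H}\partial_{t_j}$ applied to the following quantity. It is the $|H|$-th derivative at $(\tilde w,\tilde R)=0$ of
\[
f(\kappa\fa/n;V,\tilde R,\fa),\qquad V=ce^{\tilde w},\quad \fa=g+\Gamma(\tilde R,\bar{\tilde R}),
\]
evaluated on the exponentials with frequencies $\xi_j^0$, $j\in H$. The constants $c\ne0$ and $g>0$ depend on $y$ and on $t_j$, $j\notin H$, and $\kappa=z^0n_0(y)/\fa_0(y)$.

By covariance this quantity is a multiple of the same one with $c=g=1$ and another $\kappa$. As the frequencies sum to zero, that is a value of the symbol of $I_\kappa^{(|H|)}(0)$. This symbol is continuous, and by hypothesis it vanishes identically. So the limit is zero, and \eqref{sb} is proved.

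{\bf Step 4: The multilinear bound.} Since $\Re w$ is bounded and $w=2P\Re w$, we have $|V_0|\approx_A1$ and $\|\partial^j\log V_0\|_{L^\infty}\lesssim_A\lambda_k^j$ for $j\ge1$. Also $1\le\fa_0\lesssim_A1$, and $\fa_0$ has frequencies $\lesssim\lambda_k$. We can therefore split each of $V_0,\fa_0,\psi$ into a bounded part at frequency $\lesssim\lambda_k$ and dyadic parts at frequencies $\nu>\lambda_k$. The latter have size $O((\lambda_k/\nu)^{M'})$ in $L^\infty$ for every $M'$, and we separate their positive and negative frequencies. We split $R_0$ into dyadic parts at frequencies $\nu\lesssim\lambda_k$, of size $O(\nu^{-1/2})$.

Fix one part for each input. Let $\bar\nu$ be the largest of $\lambda_k$ and the background scales, and $\underline\nu$ the smallest of $\lambda_k$ and the scales of the $R_0$ parts. Put $\Lambda=\max(\lambda_1,\bar\nu)$ and $\Lambda'=\max(\lambda_3,\bar\nu)$.

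For each linear form $\ell$ occurring in the denominator of $p$, insert a smooth partition of unity in $\ell$, adapted to $|\ell|\lesssim z$ and $\pm\ell\approx2^jz$. These cutoffs are Fourier transforms of measures of bounded mass. They leave $O(\log^C(2+\Lambda/z))$ convex polytopes $\Omega$. On each piece of each $\Omega$ the denominator of $p$ is comparable to a constant.

We estimate the variation of $p$ across $\Omega$. Let $e=(1,-1,0,\dots,0)$. A vector in $\Omega-\Omega$ has the form $O(\Lambda)e+O(\Lambda')$. For the second part we use \eqref{sb}, and also for the first if $\Lambda\approx\Lambda'$.

If $\Lambda\gg\Lambda'$, then $\Xi=\tau e+O(\Lambda')$ with $|\tau|\approx\Lambda$. On the segment from $\Xi$ to $\Xi+\tau e$, each of our finitely many linear forms is either constant, or of size $\Lambda$ with a fixed sign. On that segment $p$ is thus a single rational function of bounded degree. It is $O(\cW(\Xi))$, and its denominator is comparable to a constant. Hence $|\partial_ep|\lesssim\cW/\Lambda$.

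In all cases Lemma~\ref{l:wiener} applies to $p/\sup_\Omega\cW$ with $L\lesssim\Lambda'/\min(z,\underline\nu)$. Summing over $\Omega$, we see that on the frequency support of the inputs $p$ is the Fourier transform of a measure of mass
\[
\lesssim\Lambda^{d-\frac12}\Big(\frac{\underline\nu\,\bar\nu}{\lambda_k}\Big)^{\frac12}\omega\Big(\frac\Lambda z\Big)
\log^C\Big(2+\frac\Lambda z+\frac{\Lambda'}{\underline\nu}\Big)\prod_{\rm velocities}(\text{scale})^{\frac12}.
\]
We apply H\"older's inequality, with the first two increments in $L^2$ and all other inputs in $L^\infty$. The last product turns $R_j$ into $u_{\lambda_j}$ and cancels the sizes of the $R_0$ parts. The $z$ integral converges and contributes $\Lambda^{2s}$. The factor $\underline\nu^{1/2}$ makes the sum over the $R_0$ scales converge, and leaves $\lambda_k^{1/2}$. The rapid decay in $\bar\nu/\lambda_k$ absorbs all other powers of this ratio. It also gives the factor $(\lambda_2/\lambda_1)^M$, because $\lambda_1\lesssim\max(\lambda_2,\bar\nu)$. This proves \eqref{goal}, on the line and on the circle alike. \qed

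\section{The energy estimates}\label{s:ee}

\subsection{A covariant energy density}
We look for a covariant density whose integral agrees with $\cE_\kappa+[q]$ through degree four. For a constant $\theta>0$ let $K_\theta=K/\theta$ and
\[
L=\Big(\sum_{j=0}^2\big[(z+D)^{-1}(D-K_\theta)\big]^j(z+D)^{-1}K_\theta\Big)^l .
\]
This agrees with $\chi_{z\theta}(K)$ up to cubic terms in $(U,\theta-1)$. The leading part of the density is
\[
e_{\rm main}=\Big(\fa^{-2}|LV|^2+\fa^{-3}\,\Gamma\big(P[\bar VLR],\overline{P[\bar VLR]}\big)\Big)\Big|_{\theta=n}.
\]
Here we expand in powers of $\theta^{-1}$ and only then put $\theta=n(\alpha)$. Under \eqref{cov} it is multiplied by $|c|^2g^{-2}$.

In $I_\kappa$ we have $z\theta=\kappa\fa$. Expanding in the quadratic quantity $a$ gives
\begin{equation}\label{main}
I_\kappa[e_{\rm main}]=\cE_\kappa-\int a\,\big(\pi_{11}(U,\bar U)+\pi_{00}(R,\bar R)\big)\,d\alpha+O(5),
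\end{equation}
with the bilinear symbols
\[
\pi_{11}(\xi,\xi')=(2-\kappa\partial_\kappa)[\chi_\kappa(\xi)\chi_\kappa(\xi')],\qquad
\pi_{00}(\xi,\xi')=\min(\xi,\xi')\,(3-\kappa\partial_\kappa)[\chi_\kappa(\xi)\chi_\kappa(\xi')].
\]
Set $\pi_{01}=\pi_{10}=0$. The sum of $[q]$ and the integral in \eqref{main} is the sum of the forms in $v_{\iota_1},\bar v_{\iota_2},v_{\iota_3},\bar v_{\iota_4}$ with symbols
\begin{equation}\label{ci}
c_\iota=q_\iota(\xi)\min_j\xi_j+\frac14\sum_{\substack{\{i,j\}\ \rm mixed\\ \iota_i=\iota_j=0}}\min(\xi_i,\xi_j)\,\pi_{\iota_{i'}\iota_{j'}}(\xi_{i'},\xi_{j'}).
\end{equation}
Only even $|\iota|$ occur, since $q$ is even. As in Section~\ref{s:nf}, the $\xi_j\ge0$ here are absolute frequencies.

To obtain a density we extend $c_\iota$ off the hyperplane $\xi_1+\xi_3=\xi_2+\xi_4$. With indices modulo four, let
\[
\rho=\min(\xi_1+\xi_3,\xi_2+\xi_4),\qquad \hat\xi_j=\min\big(\xi_j,\max(\rho/2,\rho-\xi_{j+2})\big).
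\]
Then $\hat\xi_j\le\xi_j$ and $\hat\xi_1+\hat\xi_3=\hat\xi_2+\hat\xi_4=\rho$. In particular $\hat\xi=\xi$ on the hyperplane. Let $\hat c_\iota(\xi,z)$ be $c_\iota(\hat\xi)$ with $\kappa$ replaced by $z$. It vanishes if some $\xi_j=0$, so we may use $v_1=-iV$ in place of $U$. Define
\[
e=e_{\rm main}+\Re\sum_\iota n^{1-\frac{|\iota|}2}\fa^{\frac{|\iota|}2-4}\,\hat c_\iota(v_{\iota_1},\bar v_{\iota_2},v_{\iota_3},\bar v_{\iota_4}),
\qquad E_s=I[e].
\]
This density is covariant of degree zero. By \eqref{main} and Proposition~\ref{p:nf},
\begin{equation}\label{O5}
I_\kappa[e]=\cE_\kappa+[q]+O(5),\qquad \tfrac d{dt}I_\kappa[e]=O(5).
\end{equation}

\begin{lemma}\label{l:e}
The symbols of $e$ vanish when at most one frequency is nonzero. They satisfy (A1), as well as

(E1) $|m|\lesssim\min(1,|\xi|/z)^{2l}\prod_{\rm velocities}|\xi_j|^{1/2}$;

(E2) if $z$ is high, then moving a high frequency by a multiple of $h$ changes $m$ by a quantity of order at least $r/2+1$.

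In particular $e$ is admissible.
\end{lemma}

\begin{proof}
When $r=0$, (E2) is just the Lipschitz property.

\emph{The leading part.} The operator $L$ is a sum of products of at least $l$ factors $(z+D)^{-1}D$ or $(z+D)^{-1}K$. Such a factor takes a frequency $\xi$ to a frequency $\xi'$, and has symbol $\zeta/(z+\xi')$. For $D$ we have $\zeta=\xi=\xi'$. For $K$ we have $\zeta=(\xi-\eta)_+$ and $\xi'=\zeta+\eta'$, where $\eta,\eta'$ are the absolute frequencies of $\bar V,V$. In both cases
\[
\frac\zeta{z+\xi'}\le\min\big(1,(\xi/\xi')^{1/2}\big)\frac{\xi'}{z+\xi'} .
\]
The symbol of $\Gamma(P[\bar VF],\overline{P[\bar VG]})$ is continuous, and is at most the geometric mean of the frequencies of $F$ and $G$. Multiplying these bounds gives (E1).

Each of the two functions to which $L$ is applied comes with a factor $\xi$ or $(\xi-\eta)_+$, where $\xi$ is its frequency. This gives the vanishing property. If $\xi$ is low, then near the limit this factor is either zero or a piecewise linear function of low frequencies alone. So $m$ has order at least $r$, and the change in (E2) has order at least $r+1$.

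\emph{The quartic part.} Averaging \eqref{qbd} over the signs of the $x_j$ bounds each $x^\iota q_\iota$. On the hyperplane the two largest frequencies are comparable, so $|\xi|\min_j\xi_j\lesssim\prod_j\xi_j^{1/2}$. This gives (E1) for the first term in \eqref{ci}. It is clear for the other terms, and it passes to $\hat c_\iota$ because $\hat\xi_j\le\xi_j$.

Now let $z$ be high. If $\rho$ is low, then all $\hat\xi_j$ are low, and near the limit they do not depend on the high frequencies. So (E2) is trivial and (A1) follows from (E1).

If $\rho$ is high, then the low indices lie in a mixed pair. For these $\hat\xi_j=\xi_j$, while the other $\hat\xi_j$ are high. The symbols $\pi(\xi,\xi')$ are divisible by $\xi\xi'$. Hence, if $r\ge1$, each term in \eqref{ci} is a Lipschitz function times a piecewise linear function of the low frequencies. This gives (E2), and also (A1) for $r=1$.

If $r=2$, say with $\xi_1,\xi_2$ low and $\iota_1=\iota_2=0$, then
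\[
\hat c_\iota=\min(\xi_1,\xi_2)\Big(q_\iota(0,0,\rho,\rho)+\frac14\pi_{\iota_3\iota_4}(\rho,\rho)\Big)+O(h^2).
\]
We have $\pi_{11}(\xi,\xi)=2\varphi+\xi\varphi'$ and $\pi_{00}(\xi,\xi)=\xi(3\varphi+\xi\varphi')$. So the bracket vanishes by \eqref{ward}, and (A1) holds.
\end{proof}

The last cancellation is what determines the powers of $\fa$ in $e_{\rm main}$ and in $z=\kappa\fa/n$.

\subsection{The time derivative}

\begin{lemma}\label{l:dt}
There is an admissible density $f$ of degree $\frac12$ such that $\frac d{dt}I_\kappa[e]=I_\kappa[f]$ for all smooth solutions.
\end{lemma}

\begin{proof}
We take
\[
f=(D_t+b_\alpha)e+\big(D_t\log(\fa/n)\big)\,z\partial_ze,
\]
where $D_te$ is computed at fixed $z$. To write this as a density, extend each symbol of $e$ to all real frequencies by replacing a frequency of the wrong sign by zero. This preserves the conclusions of Lemma~\ref{l:e}. Then
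\[
D_t\,m(f_1,\dots,f_k)=\sum_jm(f_1,\dots,D_tf_j,\dots,f_k)+\text{commutator}.
\]
If $\zeta$ is the frequency of $b$ and $e_j$ is the $j$-th unit vector, the commutator has symbol
\begin{equation}\label{com}
-i\sum_j\xi_j\big(m(\xi)-m(\xi+\zeta e_j)\big).
\end{equation}
This vanishes at $\zeta=0$. So inserting $b=P[\bar VR]+\overline{P[\bar VR]}$ amounts to the substitution $\zeta=\pm(\eta-\eta')_+$, where $\eta,\eta'$ are the absolute frequencies of the new $R$ and $V$. The result is a symbol, and $\zeta$ is low whenever the new velocity is low.

\emph{The densities $b_\alpha$, $D_tV$ and $D_t\fa$ satisfy (A1).} For the first two this follows from $|\zeta|\le\eta$ and \eqref{ww}. For the third,
\[
D_t\fa=2\Re\,\Gamma(\bar R,-i\fa V)+\text{commutator},
\]
where the commutator is \eqref{com} with $m=\gamma$. The first term clearly satisfies (A1). The commutator has three velocities, and is bounded by
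\[
|\xi_1|\min(|\zeta|,|\xi_2|)+|\xi_2|\min(|\zeta|,|\xi_1|).
\]
This has order at least one if some velocity is low, and at least two if $\xi_1,\xi_2$ are both low. If $\zeta,\xi_2$ are low and $\xi_1$ is high, then the term $j=1$ in \eqref{com} vanishes and the other has order at least two. The remaining case is symmetric.

\emph{Terms other than the commutator of $m$.} These arise in one of three ways. We multiply a term of $e$ or of $z\partial_ze$ by one of the three densities above, with factors $V,\bar V,n^{-1},\fa^{-1}$. Or we insert $D_tV$ in place of $V$. Or we insert $-i\fa V$ in place of $R$; the constant in $D_tR$ drops out by (E1). Conjugate inputs are treated in the same way. In each case (A1)--(A3) follow by adding orders, using (E1) and (A1) for $m$.

\emph{The commutator of $m$.} Let $r$ count the low velocities among the original inputs. Each term of \eqref{com} has order at least $r/2$ by (E1). If $z$ is high and $r\ge1$, the order is larger by (A1). Indeed, the only possible loss occurs when $j$ is a low velocity and $\zeta$ is high, and then the factor $\xi_j$ more than makes up for it. This proves (A2), and (A1) when the new velocity is high.

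If the new velocity is low and $z$ is high, each term has order at least $r/2+1>(r+1)/2$. For low $\xi_j$ this is due to the factor $\xi_j$, and for high $\xi_j$ it is (E2). So (A1) holds. Condition (A3) follows from (E1) and the factor $\xi_j$.

Finally, all these operations keep the terms at least quadratic and raise the degree by $\frac12$. Under \eqref{cov} they produce the extra factor $|c|g^{1/2}$, so $f$ is covariant.
\end{proof}

\subsection{Proof of Theorem~\ref{t:ee}}
Part (i) follows from Lemma~\ref{l:dt}, \eqref{O5} and Proposition~\ref{p:bal}(a).

For (ii) we compare $e$ with the admissible density
\[
\tilde e=\fa^{-2}|\chi_z(D)V|^2+n\fa^{-3}\,\Gamma\big(\chi_z(D)R,\overline{\chi_z(D)R}\big).
\]
Both terms are pointwise nonnegative, and $n,\fa\approx_A1$. Changing variables from $\kappa$ to $z$ and using Plancherel's theorem, we get $I[\tilde e]\approx_AN_s^2$. As $I_\kappa[e-\tilde e]=O(3)$, Proposition~\ref{p:bal}(b) gives
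\[
|E_s-I[\tilde e]|\lesssim_A\sum_\lambda\big(c+\min(1,\lambda_0/\lambda)^{1/2}\big)\lambda^{2s}\|u_\lambda\|_{L^2}^2 .
\]
If $c$ is small, the terms with $\lambda\gg_A\lambda_0$ are absorbed by $I[\tilde e]$. The others are $O_A(\lambda_0^{2s}N_0^2)$. \qed

\section{Continuation of solutions}\label{s:cont}

Here we prove Theorem~\ref{t:cont}. We need two elementary bounds.

\begin{lemma}\label{l:crude}
Smooth solutions satisfy
\[
\|D_tu_\lambda\|_{L^\infty}\lesssim_A\lambda^{1/2},\qquad
\Big|\frac d{dt}\big(\|U\|_{L^2}^2+\|R\|_{\dot H^{1/2}}^2\big)\Big|\lesssim_AN_0N_{1/2}.
\]
\end{lemma}

\begin{proof}
Only frequencies $\gtrsim\lambda$ of $R$ contribute to $\Theta_\lambda$. Hence $\|b\|_{\dot B^{1/2}_{\infty,2}}\lesssim_A1$ and $\|b_\alpha\|_{L^2}\lesssim_A\|R_\alpha\|_{L^2}$. We write
\[
D_tR_\lambda=P_\lambda D_tR+[b_{\ll\lambda},P_\lambda]R_\alpha+b_{\gtrsim\lambda}\partial_\alpha R_\lambda-\sum_{\nu\gtrsim\lambda}P_\lambda(b_\nu\,\partial_\alpha R_{\lesssim\nu}).
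\]
Each term is $O_A(1)$, the last by the Cauchy--Schwarz inequality in $\nu$. The same holds with $\lambda^{-1/2}|D|^{1/2}P_\lambda$ in place of $P_\lambda$.

For $w$, fix a time and a point $\alpha_0$, and let $F=b-b(\alpha_0)-(\bar R-\bar R(\alpha_0))V$. This function is holomorphic, and $|F|\lesssim_A|\alpha-\alpha_0|^{1/2}$. By \eqref{ww},
\[
w_t+b(\alpha_0)w_\alpha=F_\alpha-Fw_\alpha .
\]
Both factors in the product are holomorphic, so only $w_{\lesssim\lambda}$ contributes to $P_\lambda(Fw_\alpha)$. Since $\|\partial_\alpha w_{\lesssim\lambda}\|_{L^\infty}\lesssim_A\lambda$, we get $|D_tw_\lambda(\alpha_0)|\lesssim_A\lambda^{1/2}$.

The time derivative in the second bound equals
\[
\int b_\alpha|U|^2+2\Re(\bar UD_tU)+2\Re(DR\,\overline{D_tR})\,d\alpha .
\]
Here $\|D_tU\|_{L^2}\lesssim_A\|R_\alpha\|_{L^2}$. Also $\|D_tR\|_{L^2}\lesssim_AN_0$, because $\|a\|_{L^2}^2\le\|a\|_{L^\infty}\|R\|_{\dot H^{1/2}}^2$.
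\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cont}]
Let $H=\|\W\|_{\dot C^{1/6}}+\|R\|_{\dot C^{2/3}}$, and let $c$ be the constant of Theorem~\ref{t:ee}(ii) for $s=1$ and the bound $1+\sup A$. By Lemma~\ref{l:crude} and approximation, $\|u_\lambda(t)\|_{L^\infty}$ is Lipschitz in $t$ with constant $O(\lambda^{1/2})$.

Suppose that it exceeds $c/2$ at some time, with $\lambda$ large. Then $H\gtrsim c\lambda^{1/6}$ on an interval of length $\approx c\lambda^{-1/2}$, and the integral of $H^3$ over this interval is $\gtrsim c^4$. Since $H^3$ is integrable, this is impossible for $\lambda$ above some $\lambda_0\ge1$.

On any $[0,T']\subset[0,T)$, the approximating smooth solutions thus eventually satisfy the hypothesis of Theorem~\ref{t:ee}(ii), with this fixed $\lambda_0$. For a large $C$,
\[
\cE=2+E_1+C\big(\|U\|_{L^2}^2+\|R\|_{\dot H^{1/2}}^2\big)\approx1+N_0^2+N_1^2 .
\]
The $\lambda$-th term in $A_{1/6}$ is $\lesssim\min(\lambda^{1/6}A,H,\lambda^{-1/3}N_1)$. Hence $A_{1/6}^3\lesssim(1+H^3)\log\cE$. By \eqref{ee} and Lemma~\ref{l:crude},
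\[
\tfrac d{dt}\cE\lesssim(1+H^3)\,\cE\log\cE ,
\]
with a constant independent of $T'$. We apply Gronwall's inequality and pass to the limit. Then $N_0+N_1$ is bounded on $[0,T)$, and the local theory extends the solution.
\end{proof}

\section{Enhanced lifespan bounds}\label{s:life}

By Theorem~\ref{t:cont} and approximation, it suffices to prove the bounds in Theorems~\ref{t:life} and~\ref{t:line} for smooth solutions. We do this by bootstrap arguments.

\subsection{Proof of Theorem~\ref{t:life}}
Assume that $N_0+N_{2/3}\le\epsilon_1:=C_0\epsilon$ on $[0,T]$, with $C_0$ a large constant. By Bernstein's inequality $A+A_{1/6}\lesssim\epsilon_1$, and Theorem~\ref{t:ee} gives
\[
N_{2/3}^2\lesssim\epsilon^2+T\epsilon_1^5 .
\]
We claim the same bound for $N_0^2$. On the circle this is clear, as $N_0\le N_{2/3}$.

On the line we use Proposition~\ref{p:nf} with $l=0$, which gives the polynomial functional
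\[
E_0=\|U\|_{L^2}^2+(KR,R)+[q].
\]
By Lemma~\ref{l:exact}, the first two terms have time derivative $\sB(U,U)+2\Re\,\sB(KR,R)$. The symbols of this expression are bounded by
\begin{equation}\label{weak}
C|\xi|^{1/2}\prod_{\rm velocities}|\xi_j|^{1/2}.
\end{equation}
Extend the symbols of $[q]$ by means of $\hat\xi$. The proof of Lemma~\ref{l:e} gives (E1) with $l=0$, and (E2), for these symbols; it used \eqref{ward} only for (A1). With (E1) and (E2) alone, the proof of Lemma~\ref{l:dt} shows that the symbols of $\frac d{dt}[q]$ have order at least $r/2$ in every two scale limit. By Lemma~\ref{l:two} they too obey \eqref{weak}.

The bound \eqref{weak} survives the substitutions $V=1+iU$ and $\fa=1+\Gamma(R,\bar R)$. After them, the terms of degree at most four cancel by Proposition~\ref{p:nf}. Let $v=(U,|D|^{1/2}R)$, so that $\|\hat v\|_{L^1}\lesssim\epsilon_1$. In each form the two largest frequencies are comparable, so Young's inequality yields
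\[
\big|\tfrac d{dt}E_0\big|\lesssim\|v\|_{\dot H^{1/4}}^2\|\hat v\|_{L^1}^3\lesssim\epsilon_1^5 .
\]
In the same way $E_0=(1+O(\epsilon_1))\|v\|_{L^2}^2$. The claim follows.

For $T\le c\epsilon^{-3}$ with $c$ small, these bounds improve the bootstrap assumption. The bound for $N_\sigma$ follows from Theorem~\ref{t:ee} and Gronwall's inequality. \qed

\subsection{Proof of Theorem~\ref{t:line}}
As in \cite{Zh,DIP}, we combine the energy estimate with a Strichartz bound. Assume that on $[0,T]$ the norms in the theorem are at most $\epsilon_1=C_0\epsilon$. Since $R=VQ_\alpha$ is a product of holomorphic functions, its low frequencies are controlled by those of $Q_\alpha$. Thus
\[
\|W\|_{H^{s+1}}+\|R\|_{H^{s+1/2}}\lesssim\epsilon_1 .
\]
Fix $\frac16<\theta<s-\frac58$, and let $X=\|\W\|_{C^\theta}+\|R\|_{C^{1/2+\theta}}\gtrsim A_{1/6}$.

\begin{proposition}\label{p:str}
If $J\subset[0,T]$ is an interval with $\int_JX^2dt\le1$, then $\|X\|_{L^4(J)}\lesssim\epsilon_1$.
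\end{proposition}

Granting this, divide $[0,T]$ into intervals on which $\int X^2=1$, with $\int X^2\le1$ on the last one. By H\"older's inequality all but the last have length $\gtrsim\epsilon_1^{-4}$, and on each of them $\int X^3\lesssim\epsilon_1^2$. Hence
\[
\int_0^TA_{1/6}^3\,dt\lesssim\epsilon_1^2+T\epsilon_1^6 .
\]
For $T\le c\epsilon^{-6}$, Theorem~\ref{t:ee} gives $N_s\lesssim\epsilon$. The conserved energy
\[
\frac14\|Q\|_{\dot H^{1/2}}^2+\frac12\int(\Im W)^2(1+\Re\W)\,d\alpha
\]
is comparable to $\|(W,Q)\|_{L^2\times\dot H^{1/2}}^2$. This closes the bootstrap and proves Theorem~\ref{t:line}.

\begin{proof}[Proof of Proposition~\ref{p:str}]
We use Wu's coordinate $y=\alpha+2\Re W$ from \cite{Wu09}. As $y_\alpha-1$ is small in $H^s$, the Sobolev and H\"older norms used below are equivalent in $\alpha$ and in $y$.

Let $P^y$ be the holomorphic projection in $y$. Calder\'on's theorem \cite{Ca} states that the operator with kernel $(\delta\phi)^j/(\alpha-\beta)^{j+1}$ has $L^2$ norm at most $C^{j+1}\|\phi'\|_{L^\infty}^j$. Expanding the kernel of $P^y$ in such terms gives the case $\sigma=0$ of
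\begin{equation}\label{cal}
\|P^y-P\|_{H^\sigma\to H^\sigma}\lesssim\|\W\|_{L^\infty}\le X,\qquad0\le\sigma\le1 .
\end{equation}
The case $\sigma=1$ follows from $\partial_\alpha P^y=y_\alpha P^yy_\alpha^{-1}\partial_\alpha$, and the others by interpolation.

\emph{The equations.} Let $\varrho=R-\Theta=P[\bar YR]$. Then $\|\varrho\|_{H^{s+1/2}}\lesssim\epsilon_1X$, and so $\|\Theta\|_{C^{1/2+\theta}}\lesssim X$. From $D_tZ=\bar R$ we get $D_tW=\bar\varrho-\Theta$ and $\tilde b:=D_ty=2\Re\varrho$.

The formula $\int(1-\cos\xi\beta)\beta^{-2}d\beta=\pi|\xi|$ shows that
\[
\sM(F_1,F_2,F_3,F_4)=\frac1{4\pi}\iint\frac{\delta F_1\,\overline{\delta F_2}\,\delta F_3\,\overline{\delta F_4}}{(\alpha-\beta)^2}\,d\alpha\,d\beta .
\]
So \eqref{ex4} with $F=R$ gives
\[
PD_t\Theta=P[\bar V(U+\mathcal C)],\qquad \mathcal C=\frac1\pi\int\frac{\Re(\delta R\,\overline{\delta U})\,\delta R}{(\alpha-\beta)^2}\,d\beta .
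\]
Also $\bar PD_t\Theta=\bar P[\bar\Theta\Theta_\alpha]$, $\bar P[\bar VU]=-i\bar P|Y|^2$ and $\bar VU=i(1-|Y|^2)W_y$. With $\partial_t$ now taken at fixed $y$, we obtain
\[
\left\{
\begin{aligned}
&W_t+\Theta=-\tilde bW_y+\bar\varrho,\\
&\Theta_t-iW_y=-\tilde b\Theta_y-i|Y|^2W_y+P[\bar V\mathcal C]+\bar P\big[\bar\Theta\Theta_\alpha+i|Y|^2\big].
\end{aligned}\right.
\]
We claim that, for every $\sigma\in(\frac12,s)$, the images under $P^y$ of the right hand sides have size $O(\epsilon_1X^2)$ in $H^\sigma\times H^{\sigma-1/2}$.

The last term in each equation is antiholomorphic in $\alpha$. These two terms have size $O(\epsilon_1X)$ in $H^s\times H^{s-1/2}$; note that in $\bar P[\bar\Theta\Theta_\alpha]$ the derivative falls on the lower frequency. So \eqref{cal} provides the missing factor $X$. The term $|Y|^2W_y$ is handled by the product rule. By the same rule, for fixed $\alpha-\beta$ the numerator in $\mathcal C$ has $H^{s-1/2}$ norm $O(\epsilon_1X^2\min(1,|\alpha-\beta|^{3/2}))$, which suffices.

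For the transport terms we use an inhomogeneous dyadic decomposition in $y$. Let $(f,j)$ be $(W_y,0)$ or $(\Theta_y,\frac12)$, so that
\[
\|f_\lambda\|_{L^2}\lesssim\epsilon_1\lambda^{j-s},\qquad \|f_{\lesssim\lambda}\|_{L^\infty}\lesssim X\lambda^j .
\]
Then $\|\tilde b_\lambda f_{\lesssim\lambda}\|_{L^2}\lesssim\epsilon_1X^2\lambda^{j-s-1/2}$. For $2<p<\infty$ we have
\[
\|\tilde b\|_{L^p}\lesssim\|R\|_{L^\infty}\|Y\|_{L^p}\lesssim\epsilon_1^{2/p}X^{2-2/p}.
\]
By H\"older's inequality and interpolation, $\|\tilde b_{\ll\lambda}f_\lambda\|_{L^2}\lesssim\epsilon_1X^2\lambda^{j-s(1-2/p)}$. Taking $p$ large proves the claim.

\emph{The Strichartz bound.} The functions $v^\pm=P^y(\Theta\pm i|D_y|^{1/2}W)$ therefore satisfy
\[
\|v^\pm\|_{L^\infty H^{s+1/2}}+\|(\partial_t\pm i|D_y|^{1/2})v^\pm\|_{L^1(J;H^{\sigma-1/2})}\lesssim\epsilon_1 .
\]
At frequency $\lambda$ the kernel of the linear flow is $O(\lambda^{3/4}|t|^{-1/2})$. This gives the standard estimate
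\[
\|e^{\pm it|D|^{1/2}}f_\lambda\|_{L^4L^\infty}\lesssim\lambda^{3/8}\|f_\lambda\|_{L^2}.
\]
For dyadic $\lambda\le1$ we get $\|v^\pm_\lambda\|_{L^4L^\infty}\lesssim\epsilon_1\lambda^{3/8}$.

For $\lambda>1$ we subdivide in time, as in \cite{Ta}. Cut $J$ into $O(\lambda^{1+s-\sigma})$ intervals, on each of which the source for $v_\lambda^\pm$ has $L^1L^2$ norm at most $\epsilon_1\lambda^{-s-1/2}$. Applying the estimate on each interval and summing,
\[
\|v_\lambda^\pm\|_{L^4(J;L^\infty)}\lesssim\epsilon_1\lambda^{-\frac12-(s-\frac58)+\frac{s-\sigma}4}.
\]
With $\sigma$ close to $s$, it follows that $(P^yW_y,P^y\Theta)$ is $O(\epsilon_1)$ in $L^4(J;C^\theta\times C^{1/2+\theta})$.

\emph{The remaining parts.} For $F=W$ or $\Theta$ we have $\bar P^yF=(P-P^y)F$ and
\[
\bar P^yF_y=(P-P^y)F_\alpha+\bar P^y\big[(y_\alpha^{-1}-1)F_\alpha\big].
\]
By \eqref{cal} and the product rule, $\bar P^yW_y$ is $O(\epsilon_1X)$ in $H^s\subset C^\theta$. Likewise $\bar P^y\Theta$ is $O(\epsilon_1X)$ in $B^{1+\theta}_{2,\infty}\subset C^{1/2+\theta}$, where we use $C^\theta\cdot H^\theta\subset B^\theta_{2,\infty}$. Since $\W=y_\alpha W_y$ and $R=\Theta+\varrho$,
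\[
X\lesssim\|P^yW_y\|_{C^\theta}+\|P^y\Theta\|_{C^{1/2+\theta}}+\epsilon_1X .
\]
The last term is absorbed on the left, and the proposition follows.
\end{proof}

\appendix

\section{Piecewise polynomial symbols}\label{s:app}

The first lemma reduces bounds involving many scales to two scale limits.

\begin{lemma}\label{l:two}
On a closed convex polyhedral cone, let $\cN$ be continuous, homogeneous and piecewise polynomial. Let $\ell_1,\dots,\ell_J\ge0$ be continuous, piecewise linear, and positive almost everywhere. Let $\cW=\prod\ell_j^{c_j}$, with $c_j\in\mathbb R$ and $\sum c_j=\deg\cN$. Suppose that $\cN=O(\cW)$ as $h\downarrow0$ along every path $x^0+hx^1$, $x^0\ne0$, on which all $\ell_j$ are positive for small $h>0$. Then almost everywhere
\[
|\cN|\lesssim\cW,\qquad|\nabla\cN|\lesssim\cW/\min_j\ell_j .
\]
\end{lemma}

\begin{proof}
Add $|x|$ to the list of the $\ell_j$, with exponent zero. Subdivide into finitely many simplicial cones, on each of which $\cN$ is a polynomial and the $\ell_j$ are linear and ordered, say $\ell_1\ge\dots\ge\ell_J$. On one such cone write $x=\sum t_ie_i$ with $t_i\ge0$. Let $j(i)$ be the largest $j$ with $\ell_j(e_i)>0$. Then
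\[
\ell_j\approx\sum_{j(i)\ge j}t_i .
\]
Let $t^\beta$ be a monomial of $\cN$, and put $d_j=\sum_{j(i)=j}\beta_i$. Then
\[
t^\beta\lesssim\prod_j\ell_j^{d_j}=\cW\prod_{j\ge2}\Big(\frac{\ell_j}{\ell_{j-1}}\Big)^{\sum_{k\ge j}(d_k-c_k)} .
\]
If no $j(i)$ equals $j-1$, then $\ell_j\approx\ell_{j-1}$. Otherwise, fix positive $t_i$ and multiply those with $j(i)\ge j$ by $h$. On this path $\cW\approx h^{c_j+\dots+c_J}$. As the $t_i$ are arbitrary, the hypothesis forces $\sum_{k\ge j}(d_k-c_k)\ge0$ for every monomial.

In both cases the $j$-th factor is bounded, which proves the first estimate. Differentiating in $t_i$ removes one factor $\ell_{j(i)}$ from the bound for $t^\beta$, which proves the second.
\end{proof}

The second lemma is a variant of the classical logarithmic bound for the Lebesgue constants of polyhedra.

\begin{lemma}\label{l:wiener}
Let $\Omega\subset\mathbb R^k$ be a convex polytope with nonempty interior, which is a union of a bounded number of simplices. On each simplex let $p$ be a quotient of polynomials of bounded degree, with denominator comparable to a constant. Suppose that $|p|\lesssim1$ and that, for some $L\ge2$,
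\[
|p(x)-p(x')|\le L\tau\qquad\text{whenever }x,x'\in\Omega,\quad x-x'\in\tau(\Omega-\Omega).
\]
Then $p$ agrees on $\Omega$ with the Fourier transform of a function of $L^1$ norm $O(\log^kL)$.
\end{lemma}

\begin{proof}
Let $\Delta$ be a simplex in a fixed ball, and let $g$ be a bounded quotient on $\Delta$ of the kind above. We first show that
\begin{equation}\label{leb}
\int_{|y|\le\rho}|\widehat{g1_\Delta}(y)|\,dy\lesssim\log^k\rho,\qquad\rho\ge2 .
\end{equation}
An affine change of variables reduces this to the standard simplex, with $\rho$ replaced by $C\rho$. There $g$ has bounded derivatives, so it extends to a function whose Fourier transform has bounded $L^1$ norm. It is therefore enough to integrate $|\widehat{1_\Delta}|$ over an arbitrary ball of radius $\rho$.

Up to a constant, $\widehat{1_\Delta}(y)$ is the divided difference of $e^{-it}$ at the points $y_0=0,y_1,\dots,y_k$. Cauchy's formula, on the boundary of the union of the unit discs around these points, gives
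\[
|\widehat{1_\Delta}(y)|\lesssim\sum_j\prod_{i\ne j}(1+|y_i-y_j|)^{-1}.
\]
This proves \eqref{leb}.

The lemma is affine invariant. By John's theorem we may assume that $\Omega$ lies between two concentric balls of radii $1$ and $k$. Then $p$ is $L$-Lipschitz. The nearest point map onto $\Omega$ is $1$-Lipschitz, and it is affine on each of a bounded number of polyhedra. Compose $p$ with this map, and multiply by a fixed piecewise affine cutoff which equals one on the larger ball.

We obtain an extension $\tilde p$ such that both $\tilde p$ and $L^{-1}\nabla\tilde p$ are sums of a bounded number of functions $g1_\Delta$. We use \eqref{leb} for $\tilde p$ when $|y|\le L$, and for $L^{-1}\nabla\tilde p$ when $|y|\approx2^jL$. This gives
\[
\|\widehat{\tilde p}\|_{L^1}\lesssim\sum_{j\ge0}2^{-j}\log^k(2^jL)\lesssim\log^kL . \qedhere
\]
\end{proof}

\end{document}
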